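\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[round]{natbib}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}{Example}[section]

\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Id}{\mathrm{Id}}

\title{Optimal Inapproximability of Fractional Quadratic Programming
and Distributional Discriminant Analysis via Tree Codes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fitting a linear discriminant function to $p$ histogram-valued variables requires maximizing a ratio of positive semidefinite quadratic forms over the non-negative orthant. We prove that, for every $\varepsilon>0$, this maximum is NP-hard to approximate within $p^{1/2-\varepsilon}$, already for two groups. The exponent $1/2$ is optimal. The result follows from the same threshold, $n^{1/2-\varepsilon}$, for maximizing the squared Euclidean norm over a polytope given by linear equations and only $n$ inequalities. The diameter of such a polytope is NP-hard to approximate within $n^{1/4-\varepsilon}$. The reduction is deterministic and does not use the PCP theorem. It rests on short fingerprints, built from tree codes, whose distance is certified by a linear program of polynomial size.
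\end{abstract}

\section{Introduction}\label{s1}

When many records are summarized for each statistical unit, the cells of the data table hold intervals or histograms. \citet{dba20} extended Fisher's linear discriminant analysis to such tables. Each cell is represented by its quantile function, and the score of a unit is a combination of these functions and of their reflections. The score must again be a quantile function, so the weights must be non-negative. Fisher's eigenvalue problem then becomes
\begin{equation}\label{cfqp}
\lambda^*=\max\left\{\frac{\gamma'B\gamma}{\gamma'W\gamma}:\ \gamma\in\R^n,\ \gamma\ge0,\ \gamma\ne0\right\},
\end{equation}
where $B\succeq0$ and $W\succ0$ measure the variability between and within groups, and $n=2p$ for $p$ variables.

\begin{example}
Suppose that the units are instruments, each described by $p$ histograms of measurement errors that are symmetric about zero. Groups of instruments can then differ only in the spread and shape of their errors. Every histogram coincides with its reflection, so the scores are the non-negative combinations of $p$ quantile functions. Fisher's eigenvector cannot be used when it has entries of both signs.
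\end{example}

\citet{dba20} report that branch and bound could not establish optimality even for small instances of \eqref{cfqp}, whereas the doubly non-negative relaxation of \citet{abj14} closed the gap in all their experiments. This raises the question of what an efficient method can guarantee on arbitrary data. We show that, unless $\mathrm{P}=\mathrm{NP}$, no polynomial-time method approximates $\lambda^*$ within $p^{1/2-\varepsilon}$ (Theorem~\ref{thData}). The obstacle is a basic problem of global optimization. Given linear equations for a probability vector $\gamma\in\R^n$, it is NP-hard to tell whether some solution has $\|\gamma\|^2\ge n^{-1/2}/4$ or all solutions have $\|\gamma\|^2\le n^{-1+\varepsilon}$ (Theorem~\ref{thMain}). These lower bounds are the contribution of the paper. We include short upper bounds only to show that the exponent cannot be raised.

Exact norm maximization over a polytope is NP-hard \citep{bgkl90}. For quadratic programming, \citet{br95} excluded a factor $2^{(\log n)^\delta}$, for some $\delta>0$, unless NP has quasi-polynomial algorithms; see \citet{br02} for norms. For the related problem of maximizing $\|\gamma\|_2/\|\gamma\|_1$ over a subspace, \citet{bh26} recently excluded $2^{(\log n)^{1-\varepsilon}}$ under the randomized form of that assumption. All these factors are $n^{o(1)}$. Polynomial lower bounds are known for bodies given by an oracle \citep{bgkkls98}, but they do not apply to explicit inequalities. Polynomial factors have lately been obtained for codes and lattices, by direct reductions from 3SAT that use tables of polynomial evaluations; see \citet{hs26}, \citet{gao26} and the work cited there. We also use evaluation tables. Those reductions count non-zero entries subject to equations over a finite field, while here the weights are real and may be mixed in arbitrary proportions.

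Section~\ref{s2} sets out the optimization problems and the relation between them. Section~\ref{s3} constructs the fingerprints and their linear program. Section~\ref{s4} proves the main theorem, and Section~\ref{s5} transfers it to histogram and interval data. Section~\ref{s6} closes with open questions.

\section{Concepts about the discriminant problem}\label{s2}

A prime denotes transposition, $\one$ is the all-ones vector and $X\bullet Y=\operatorname{trace}(XY)$. The norm $\|\cdot\|$ is the Euclidean norm for vectors and the $L^2[0,1]$ norm for functions. To \emph{approximate} a quantity $\lambda\ge0$ \emph{within} $\rho$ is to output a number in $[\lambda,\rho\lambda]$. A method that finds a feasible point with at least $1/\rho$ of the optimal value yields such a number.

\subsection{Scores and their variability}\label{s2.1}

Let $\Psi^{-1}_{ij}$ be the quantile function of variable $j$ for unit $i$. Values are taken to be uniform within subintervals, so this function is piecewise linear for a histogram and linear for an interval. The Mallows distance between two distributions is the $L^2$ distance between their quantile functions.

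\begin{definition}[\citealp{dba20}]
For $\gamma=(a,b)\ge0$, with $a,b\in\R^p$, the \emph{score} of unit $i$ is
\[
S_i(t)=\sum_{j=1}^p a_j\Psi^{-1}_{ij}(t)-\sum_{j=1}^p b_j\Psi^{-1}_{ij}(1-t).
\]
Let the units form groups $G_1,\dots,G_s$. Write $\overline S_k$ for the mean score in $G_k$ and $\overline S$ for the overall mean. The matrices in \eqref{cfqp} are given by
\[
\gamma'B\gamma=\sum_{k=1}^s|G_k|\,\|\overline S_k-\overline S\|^2,\qquad
\gamma'W\gamma=\sum_{k=1}^s\sum_{i\in G_k}\|S_i-\overline S_k\|^2 .
\]
\end{definition}

\subsection{The doubly non-negative bound}\label{s2.2}

The relaxation used by \citet{dba20} is the semidefinite program
\[
\bar\lambda=\max\{B\bullet\Gamma:\ W\bullet\Gamma=1,\ \Gamma\succeq0,\ \Gamma\ge0\},
\]
which can be solved to any accuracy in polynomial time. The following estimate combines matrix scaling with a rounding in the style of \citet{nrt99}. It is not used in the hardness proofs.

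\begin{proposition}\label{prUpper}
For $B\succeq0$ and $W\succ0$ of order $n$, we have $\lambda^*\le\bar\lambda\le\bigl(1+4\sqrt{n\ln(2n)}\bigr)\lambda^*$.
\end{proposition}

\begin{proof}
Multiples of $\gamma\gamma'$ give the first inequality. For the second, let $\Gamma$ be feasible. By continuity we may assume that its entries are positive. Then $\Delta\Gamma\Delta$ is doubly stochastic for some positive diagonal $\Delta$ \citep{si64}. The change of variables $\gamma\mapsto\Delta\gamma$ preserves the orthant, so we may assume $\Gamma\one=\one$. Hence $\Gamma^2\preceq\Gamma$ and $\one\one'\preceq n\Gamma$.

For $\eta>0$, let $R$ be the part of the spectral decomposition of $\Gamma$ with eigenvalues at most $\eta$. Then $\Gamma\preceq\Gamma^2/\eta+R$. The columns of $\Gamma$ are non-negative, so $B\bullet\Gamma^2\le\lambda^*\,W\bullet\Gamma^2\le\lambda^*$.

Let $g\sim N(0,R)$ and $\rho=\max_i|g_i|$. Both vectors $\rho\one\pm g$ are non-negative. The parallelogram identity therefore gives $g'Bg\le\lambda^*(\rho^2\,\one'W\one+g'Wg)$. Since $\E\exp(g_i^2/(4\eta))\le\sqrt2$, Jensen's inequality gives $\E\rho^2\le4\eta\ln(2n)$. Taking expectations,
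\[
B\bullet\Gamma\le\lambda^*\bigl(1/\eta+4n\eta\ln(2n)+1\bigr).
\]
Choose $1/\eta=2\sqrt{n\ln(2n)}$.
\end{proof}

\subsection{Sections of the simplex}\label{s2.3}

\begin{definition}
For an integer matrix $A$ with $n$ columns, put
\[
P(A)=\{\gamma\in\R^n:\ \gamma\ge0,\ \one'\gamma=1,\ A\gamma=0\}.
\]
If $P(A)\neq\emptyset$, put $\nu(A)=\max\{\|\gamma\|^2:\gamma\in P(A)\}$, so that $1/n\le\nu(A)\le1$.
\end{definition}

The value $\nu=\nu(A)$ is easy to approximate within $\sqrt n$. As in \citet{pec12}, solve $n$ linear programs to find a point $\gamma\in P(A)$ whose largest coordinate is maximal. That coordinate is at least $\nu$, so $\|\gamma\|^2\ge\max\{\nu^2,1/n\}\ge\nu/\sqrt n$.

\begin{proposition}\label{prPenalty}
Given $A$ with $P(A)\ne\emptyset$, one can compute in polynomial time an integer matrix $K$ with $n$ rows such that $KK'\succ0$ and
\[
\frac{\nu(A)}2\le\max_{\gamma\ge0,\ \gamma\ne0}\frac{\|\gamma\|^2}{\|K'\gamma\|^2}\le2\nu(A).
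\]
\end{proposition}

\begin{proof}
Let the integer $\alpha\ge1$ bound the absolute values of the entries of $A$, and put $H=n^2\,n!\,\alpha^n$. By the error bound for linear systems \citep[Theorem 10.5]{sc86} and Cramer's rule, every probability vector $\gamma$ is within distance $H\|A\gamma\|$ of $P(A)$.

Put $L=nH$ and $K=[\,\Id\ \ \one\ \ LA'\,]$. By homogeneity it suffices to consider probability vectors, for which $\|K'\gamma\|^2=\|\gamma\|^2+1+L^2\|A\gamma\|^2$. Since $\nu\ge1/n$,
\[
\|\gamma\|^2\le\bigl(\sqrt\nu+H\|A\gamma\|\bigr)^2\le2\nu\bigl(1+L^2\|A\gamma\|^2\bigr)\le2\nu\|K'\gamma\|^2 .
\]
At a point of $P(A)$ of maximal norm, the ratio is $\nu/(1+\nu)\ge\nu/2$.
\end{proof}

\section{Fingerprints certified by a linear program}\label{s3}

Fix an integer $w\ge5$ and a prime $q\ge(16w)^w$, and let $\F$ be the field with $q$ elements. Both $w$ and $q$ are constants. Let $\varphi$ be a 3-CNF formula without repeated clauses, in variables $x_1,\dots,x_N$. By adding unused variables we may assume that $N=2^D$ with $D\ge1$. Put
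\[
c=wD,\qquad M=q^c,\qquad \theta=q^{2/w}.
\]
Then $M$ is polynomial in $N$, and
\begin{equation}\label{eqPar}
q^D=M^{1/w},\qquad \theta^c=M^{2/w},\qquad 8w\,q^{1/w}\le\theta/2 .
\end{equation}

We shall attach $M$ fingerprints to each assignment, each with $M$ possible values, so that different assignments share very few of them. An ordinary error-correcting code would do that much. We need the property to persist when assignments are replaced by the solutions of a small linear program.

Fingerprints of blocks of variables will be merged in pairs, as in the tree hashing of \citet{wc81}. Fresh randomness of logarithmic length in each of the $D$ rounds would give more than polynomially many fingerprints. Instead, all rounds use the same word in $\F^c$, and a tree code limits the loss to the constant factor $q$ per round.

\subsection{Tree codes}\label{s3.1}

Tree codes are due to \citet{sch96}. We need the standard convolutional form and include its proof.

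\begin{proposition}\label{prCode}
One can find, in time polynomial in $M$, vectors $g_0,\dots,g_c\in\F^{2w}$ with the following property. If $1\le\ell\le c+1$ and $\delta_0,\dots,\delta_{\ell-1}\in\F$ with $\delta_0\ne0$, then fewer than $\ell/w$ of the vectors
\[
\sum_{i=0}^j\delta_i\,g_{j-i},\qquad j=0,\dots,\ell-1,
\]
are zero.
\end{proposition}

\begin{proof}
Choose the $g_j$ independently and uniformly. For fixed $\delta$, the $\ell$ vectors are independent and uniform, because the system is triangular and $\delta_0\ne0$. The probability that at least $\ell/w$ of them vanish is thus at most $2^\ell q^{-2\ell}$. There are fewer than $q^\ell$ strings $\delta$ of length $\ell$, and $\sum_{\ell\ge1}(2/q)^\ell<1$. So a suitable choice exists. Exhaustive search finds it in $q^{O(wc)}=M^{O(w)}$ steps.
\end{proof}

\subsection{Merging two labellings}\label{s3.2}

Consider the tree whose nodes are the words $u$ over $\F$ of length $|u|\le c$. Its root is the empty word $\varnothing$, and the children of a word $u$ with $|u|<c$ are the words $uz$, $z\in\F$. It has $M$ leaves. Write $u_{\le j}$ for the prefix of $u$ of length $j$.

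A \emph{labelling} is a map $y$ from the nodes to $\F$. For a node $u$, the string of labels on the path to $u$ and its encoding are
\[
y[u]=\bigl(y(u_{\le0}),y(u_{\le1}),\dots,y(u)\bigr),\qquad
C(y,u)=\sum_{j=0}^{|u|}y(u_{\le j})\,g_{|u|-j}\in\F^{2w}.
\]

\begin{definition}\label{defMerge}
The \emph{merge} $y=y_0*y_1$ of two labellings is defined by $y(\varnothing)=0$ and
\[
y(uz)=\bigl\langle\,(C(y_0,u),C(y_1,u)),\ (1,z,\dots,z^{4w-1})\,\bigr\rangle .
\]
Thus the children of $u$ carry the values of the polynomial whose $4w$ coefficients are the entries of $C(y_0,u)$ and $C(y_1,u)$.
\end{definition}

The merge is a linear function of the pair $(y_0,y_1)$, and $y[u]$ is determined by $y_0[u]$ and $y_1[u]$. Call $u$ \emph{null} for $y$ if $y[u]=0$. Give each node $u$ the weight $\theta^{-|u|}$, and put
\[
\Phi(y)=1+\sum_{u\text{ null for }y}\theta^{-|u|}.
\]

\begin{proposition}\label{prMerge}
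For arbitrary labellings $y_0$ and $y_1$,
\[
\Phi(y_0*y_1)\le q\,\min\{\Phi(y_0),\Phi(y_1)\}.
\]
\end{proposition}

\begin{proof}
We prove the bound for $y_0$; the argument for $y_1$ is identical. Put $y=y_0*y_1$ and $\omega=\Phi(y_0)-1$.

Call $b$ a \emph{boundary node} if $y_0(b)\ne0$ and $y_0$ vanishes at all proper prefixes of $b$. Such a node is either the root or a child of a node that is null for $y_0$. The boundary nodes therefore have total weight at most $1+q\omega/\theta$. Every node is null for $y_0$ or has a boundary node as a prefix, possibly itself.

Fix a boundary node $b$ and $\ell\ge1$. We count the downward paths $b=b_0,b_1,\dots,b_\ell$ whose last node is null for $y$. Since $y_0$ vanishes above $b$,
\[
C(y_0,b_j)=\sum_{i=0}^j y_0(b_i)\,g_{j-i}.
\]
By Proposition~\ref{prCode}, the set $Z=\{0\le j<\ell:\ C(y_0,b_j)=0\}$ has fewer than $\ell/w$ elements.

Fix $Z$ and build the path one step at a time. If $j\in Z$, there are at most $q$ choices for $b_{j+1}$. If $j\notin Z$, the labels of $y$ at the children of $b_j$ are the values of a non-zero polynomial of degree less than $4w$. Since $y(b_{j+1})=0$, there are then fewer than $4w$ choices. Summing over $Z$ and using \eqref{eqPar}, the number of paths is at most
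\[
2^\ell(4w)^\ell q^{\ell/w}\le(\theta/2)^\ell .
\]
This bound also holds for $\ell=0$. So the nodes with prefix $b$ that are null for $y$ have total weight at most $\theta^{-|b|}\sum_{\ell\ge0}2^{-\ell}=2\theta^{-|b|}$. As $\theta\ge4$ and $q\ge3$,
\[
\Phi(y)\le1+\omega+2(1+q\omega/\theta)\le q(1+\omega). \qedhere
\]
\end{proof}

\subsection{The linear program of a formula}\label{s3.3}

The \emph{blocks} are the intervals obtained from $[N]=\{1,\dots,N\}$ by repeated halving, including $[N]$ and the singletons. An assignment $x\in\{0,1\}^N$ determines a labelling $y_I$ for every block $I$. The labelling $y_{\{i\}}$ is constant and equal to $x_i$, and $y_I=y_{I_0}*y_{I_1}$ when $I$ has halves $I_0,I_1$. From now on $y$ stands for $y_{[N]}$. The fingerprints of $x$ are the strings $y[v]$ at the leaves $v$.

We relax this construction with locally consistent tables, in the manner of \citet{sa90}. Regard each $x_i$, and each $y_I(u)$ with $|I|>1$, as a formal symbol taking values in $\F$. For every $u$, let $y_{\{i\}}(u)$ be another name for the symbol $x_i$.

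\begin{definition}\label{defLP}
A \emph{window} is a set of symbols of one of the following two types.
\begin{enumerate}
\item[(a)] For a block $I$ with halves $I_0,I_1$, an index $i\in I$ and a node $u$, the window $(I,i,u)$ consists of $x_i$ and the symbols in $y_I[u]$, $y_{I_0}[u]$ and $y_{I_1}[u]$.
\item[(b)] For a clause of $\varphi$ and a leaf $v$, the window consists of the variables of the clause and the symbols in $y[v]$.
\end{enumerate}
An assignment to a window is \emph{admissible} if all its $x$-symbols lie in $\{0,1\}$ and the following holds. In type (a), $y_I[u]$ results from $y_{I_0}[u]$ and $y_{I_1}[u]$ by Definition~\ref{defMerge}. In type (b), the clause is satisfied.

The polytope $Q(\varphi)$ consists of the families $\mu$ of probability distributions, one on the admissible assignments of each window, in which any two distributions have the same marginal on their common symbols.
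\end{definition}

There are at most $(2ND+(2N+1)^3)M\le q^DM$ windows, each with at most $3c+4$ symbols. So $\mu$ has at most $q^{D+4}M^4\le M^5$ coordinates. The polytope is described by their non-negativity and by polynomially many linear equations.

Fix $\mu\in Q(\varphi)$. Any set of symbols contained in a window has a well-defined distribution. Probabilities below refer to that distribution, and a tilde marks a second, independent draw from it.

\begin{proposition}\label{prDistance}
For every $\mu\in Q(\varphi)$ and every $i\in[N]$,
\[
\sum_{v\in\F^c}\Pr\bigl(x_i\ne\tilde x_i,\ y[v]=\tilde y[v]\bigr)\le M^{3/w}.
\]
\end{proposition}

\begin{proof}
For each block $J$ containing $i$, put
\[
\beta_J=\Pr(x_i\ne\tilde x_i)+\sum_u\theta^{-|u|}\Pr\bigl(x_i\ne\tilde x_i,\ y_J[u]=\tilde y_J[u]\bigr).
\]
Each event involves symbols from a single window, so $\beta_J$ is well defined. For $J=\{i\}$ the sum vanishes, so $\beta_{\{i\}}\le1$.

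Let $I\ni i$ have halves $I_0,I_1$, and let $J$ be the half containing $i$. We glue the tables of the windows $(I,i,u)$, over all $u$, into one joint distribution. First draw the window $(I,i,\varnothing)$ from its table. The window $(I,i,uz)$ consists of the window $(I,i,u)$ and of new symbols located at $uz$. Going down the tree, draw these new symbols from the table of $(I,i,uz)$, conditioned on the values already drawn for $(I,i,u)$.

Each symbol is drawn exactly once. The marginals agree, so by induction on $|u|$ each window $(I,i,u)$ is distributed according to its table. We obtain a random bit $x_i$ and random labellings of the whole tree, and admissibility gives $y_I=y_{I_0}*y_{I_1}$ with probability one.

Take two independent samples of this kind. By linearity,
\[
y_I-\tilde y_I=(y_{I_0}-\tilde y_{I_0})*(y_{I_1}-\tilde y_{I_1}).
\]
Let $\chi$ be the indicator of $x_i\ne\tilde x_i$. Proposition~\ref{prMerge} applies to arbitrary labellings, so
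\[
\beta_I=\E\bigl[\chi\,\Phi(y_I-\tilde y_I)\bigr]\le q\,\E\bigl[\chi\,\Phi(y_J-\tilde y_J)\bigr]=q\,\beta_J .
\]
The glued distribution changes with $I$, but the numbers $\beta_J$ depend only on $\mu$. The $D$ inequalities between $\{i\}$ and $[N]$ can therefore be chained, giving $\beta_{[N]}\le q^D$. Keeping only the leaves in $\beta_{[N]}$ bounds the required sum by $\theta^cq^D=M^{3/w}$.
\end{proof}

The first entry of $y[v]$ is always $0$. We may thus define a probability vector $\zeta(\mu)$ on the set $\Omega=\F^c\times\F^c$, which has $M^2$ elements, by
\[
\zeta(\mu)_{v,f}=\frac1M\Pr\bigl(y[v]=(0,f)\bigr).
\]
Reading this probability from the table of the window $([N],1,v)$ makes $\zeta$ a linear map.

\begin{proposition}\label{prGap}
If $\varphi$ is satisfiable, some $\mu\in Q(\varphi)$ has $\|\zeta(\mu)\|^2=M^{-1}$. If $\varphi$ is unsatisfiable, every $\mu\in Q(\varphi)$ has $\|\zeta(\mu)\|^2\le M^{-2+4/w}$.
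\end{proposition}

\begin{proof}
A satisfying assignment determines a value for every symbol. The corresponding point masses form a point $\mu\in Q(\varphi)$, and $\zeta(\mu)$ has $M$ entries equal to $1/M$.

Now let $\varphi$ be unsatisfiable. Fix $(v,f)$ with $\pi=\Pr(y[v]=(0,f))>0$, and put
\[
\alpha_i=\Pr\bigl(x_i=1\mid y[v]=(0,f)\bigr).
\]
We claim that $\alpha_i\in[1/3,2/3]$ for some $i$. Suppose not, and round each $\alpha_i$ to the nearest integer. Take any clause, and condition the table of its window at $v$ on $y[v]=(0,f)$. Each of its variables differs from the rounded value with probability less than $1/3$. With positive probability none differs, so by admissibility the rounded values satisfy the clause. They would then satisfy $\varphi$, a contradiction.

By the claim,
\[
\sum_{i=1}^N\Pr\bigl(x_i\ne\tilde x_i,\ y[v]=\tilde y[v]=(0,f)\bigr)
=\pi^2\sum_{i=1}^N2\alpha_i(1-\alpha_i)\ge\frac49\,\pi^2 .
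\]
Sum over $(v,f)$ and apply Proposition~\ref{prDistance}. Since $\frac94N\le q^D=M^{1/w}$,
\[
M^2\|\zeta(\mu)\|^2\le\tfrac94N M^{3/w}\le M^{4/w}. \qedhere
\]
\end{proof}

\section{Hardness of the constrained fractional quadratic problem}\label{s4}

\subsection{The main theorem}\label{s4.1}

The gap in Proposition~\ref{prGap} is nearly the square root of the length of $\zeta$. However, $Q(\varphi)$ has many more coordinates than $\zeta$, and each costs an inequality. Tensor powers are a familiar way to enlarge a gap \citep[see, for example,][]{dms03}, but an ordinary tensor power would raise this overhead to the same power as the gap. We branch only on the coordinates of $\zeta$, so that the overhead is paid once.

\begin{theorem}\label{thMain}
For every $\varepsilon>0$ there is a deterministic polynomial-time algorithm that maps a 3-CNF formula $\varphi$ in $N$ variables to an integer matrix $A$ with $n\ge N$ columns, such that $P(A)\ne\emptyset$ and
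\[
\varphi\text{ satisfiable}\ \Longrightarrow\ \nu(A)\ge\tfrac14\,n^{-1/2},\qquad
\varphi\text{ unsatisfiable}\ \Longrightarrow\ \nu(A)\le n^{-1+\varepsilon}.
\]
\end{theorem}

\begin{proof}
Apply Section~\ref{s3} with $w\ge\max\{5,5/\varepsilon\}$.

\emph{The system.} For every word $e$ over $\Omega$ of length at most $w$, introduce a variable $T_e\ge0$. For every word $e$ of length less than $w$, introduce a copy $\mu^e\ge0$ of the coordinates of $Q(\varphi)$. Require that $T_\varnothing=1$ and that, for $|e|<w$:
\begin{itemize}
\item the tables of $\mu^e$ have agreeing marginals, and each has total mass $T_e$;
\item $T_{e\omega}=\zeta(\mu^e)_\omega$ for every $\omega\in\Omega$.
\end{itemize}
The number $n$ of variables satisfies
\begin{equation}\label{eqSize}
M^{2w}\le n\le2M^{2w}+2M^{2w-2}M^5\le M^{2w+4}.
\end{equation}
If $T_e>0$, then $\mu^e/T_e\in Q(\varphi)$. If $T_e=0$, then $\mu^e=0$. In both cases $\sum_\omega T_{e\omega}=T_e$. So $\sum_{|e|=j}T_e=1$ for each $j$, and every variable lies in $[0,1]$.

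\emph{The gap.} If $\varphi$ is satisfiable, take $\mu$ from Proposition~\ref{prGap} and set $\mu^e=T_e\mu$ recursively. This gives a solution with $\sum_{|e|=w}T_e^2=M^{-w}$.

If $\varphi$ is unsatisfiable, every solution has $\sum_\omega T_{e\omega}^2\le M^{-2+4/w}T_e^2$ for all $|e|<w$. By induction, $\sum_{|e|=w}T_e^2\le M^{4-2w}$.

\emph{Normalization.} Call all variables other than the $T_e$ with $|e|=w$ auxiliary, and divide each auxiliary variable by $n$. Their squares now sum to at most $1/n$. Their sum is at most $1$, and it is the same for all solutions, because $\sum_{|e|=j}T_e=1$ and every table of $\mu^e$ has mass $T_e$. Hence the sum of all the variables is a constant $\tau\in[1,2]$.

All equations except $T_\varnothing=1$ are homogeneous, and they force the sum of all the variables to equal $\tau T_\varnothing$. Replace $T_\varnothing=1$ by the condition that this sum is $1$. This divides every solution by $\tau$. After clearing denominators, the solution set has the form $P(A)$.

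If $\varphi$ is satisfiable, \eqref{eqSize} gives $\nu(A)\ge M^{-w}/4\ge n^{-1/2}/4$. If it is unsatisfiable, every $\gamma\in P(A)$ has
\[
\|\gamma\|^2\le M^{4-2w}+\frac1n\le M^{5-2w}\le\frac{M^9}{n}\le n^{-1+9/(2w)}\le n^{-1+\varepsilon}.
\]
Finally, test by linear programming whether $P(A)$ is empty. If so, $\varphi$ is unsatisfiable, and we output instead the equations $\gamma_1=\dots=\gamma_n$, for which $\nu=1/n$. Since $w$ is constant, every step takes polynomial time.
\end{proof}

\subsection{Discussion of the result}\label{s4.2}

\begin{corollary}\label{corMain}
For every $\varepsilon\in(0,1/4)$, each of the following tasks is NP-hard.
\begin{enumerate}
\item[(i)] Approximating $\nu(A)$ within $n^{1/2-\varepsilon}$.
\item[(ii)] Approximating the value of \eqref{cfqp} within $n^{1/2-\varepsilon}$, even when $B=\Id$.
\item[(iii)] Approximating within $n^{1/4-\varepsilon}$ the Euclidean diameter, or the circumradius, of a polytope in $\R^n$ given by linear equations and $n+1$ inequalities.
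\item[(iv)] Given a convex quadratic $f$ on such a polytope, with extreme values $f_{\min}$ and $f_{\max}$, finding a feasible $\gamma$ with
\[
f_{\max}-f(\gamma)\le(1-n^{-1/2+\varepsilon})(f_{\max}-f_{\min}).
\]
\end{enumerate}
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thMain} with $\varepsilon/2$, and pad the formula so that $n$ is large enough to absorb constant factors. This gives (i). Proposition~\ref{prPenalty} gives (ii), with $W=KK'$.

For (iii) and (iv), use the polytope $\{\gamma\ge0:\ \one'\gamma\le1,\ A\gamma=0\}$, which is the convex hull of $P(A)$ and the origin. Its diameter and circumradius lie between $\sqrt{\nu(A)}/2$ and $2\sqrt{\nu(A)}$. On this polytope, $f(\gamma)=\|\gamma\|^2$ has $f_{\min}=0$ and $f_{\max}=\nu(A)$.
\end{proof}

The exponent in (i) is optimal by the algorithm of Section~\ref{s2.3}, and the exponent in (ii) is optimal by Proposition~\ref{prUpper}. In both statements $n$ counts the inequalities as well as the variables. This matters for \eqref{cfqp}, where each inequality takes up one of the weights.

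Statement (iv) uses the error measure of \citet{br95}. It replaces their subpolynomial factor by a polynomial one, needs only $\mathrm P\ne\mathrm{NP}$, and holds for convex objectives.

\section{Application -- Discriminant analysis of histogram and interval data}\label{s5}

The matrices of Section~\ref{s2.1} have a special form, since each quantile function enters together with its reflection. We now show that the hard instances arise from data tables.

\begin{theorem}\label{thData}
For every $\varepsilon\in(0,1/2)$, it is NP-hard to approximate within $p^{1/2-\varepsilon}$ the optimal discriminant ratio $\lambda^*$ of a rational data table with $p$ variables and $W\succ0$. This holds in each of the following cases:
\begin{enumerate}
\item[(a)] there are two groups of equal size, and all cells are histograms with $4p$ subintervals of equal weight;
\item[(b)] there are $2p$ groups of equal size, and all cells are intervals.
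\end{enumerate}
\end{theorem}

\begin{proof}
Take $A$ from Theorem~\ref{thMain}, applied with $\varepsilon/2$, and let $p$ be its number of columns. Let $K$ be the $p\times r$ matrix of Proposition~\ref{prPenalty}.

Call a function $h$ on $[0,1]$ \emph{odd} if $h(1-t)=-h(t)$. We choose odd functions $h$ and $f_{kj}$, for groups $k=1,\dots,s$ and variables $j=1,\dots,p$, such that
\begin{equation}\label{eqOdd}
\sum_{k=1}^sf_{kj}=0\quad\text{for all }j,\qquad
\sum_{k=1}^s\Bigl\|\sum_{j=1}^p\xi_jf_{kj}\Bigr\|^2=2\|h\|^2\|\xi\|^2\quad\text{for all }\xi\in\R^p .
\end{equation}
In case (a), let $h_j$ be the odd function whose restriction to $[0,1/2]$ is the symmetric tent of height $1$ supported on $[\frac{j-1}{2p},\frac{j}{2p}]$. These functions are orthogonal and have equal norms. Take $s=2$, $h=h_1$, $f_{1j}=h_j$ and $f_{2j}=-h_j$.

In case (b), take $s=2p$ and $h(t)=2t-1$. Put $f_{jj}=h$ and $f_{p+j,j}=-h$, and let all other $f_{kj}$ be zero.

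Group $k$ has $2r+2p$ units. For each $l\le r$ and each sign, it has a unit $i$ with
\[
\Psi^{-1}_{ij}(t)=\kappa(2t-1)+f_{kj}(t)\pm K_{jl}\,h(t),\qquad j=1,\dots,p.
\]
For each $l\le p$ and each sign, it has a unit $i$ with
\[
\Psi^{-1}_{ij}(t)=\kappa(2t-1)+f_{kj}(t)\pm\Id_{jl},\qquad j=1,\dots,p.
\]
Here $\kappa=2p\,(2+\max_{j,l}|K_{jl}|)$. The functions $h$ and $f_{kj}$ are continuous, with slopes at most $4p$ in absolute value, so every $\Psi^{-1}_{ij}$ is continuous and strictly increasing. It is linear on each of $4p$ equal pieces in case (a), and linear in case (b). These are therefore quantile functions of the required kind.

In a score, an odd term of $\Psi^{-1}_{ij}$ is multiplied by $a_j+b_j$ and a constant term by $a_j-b_j$. The signed terms cancel in each group mean. With $\xi=a+b$, \eqref{eqOdd} gives
\[
\gamma'B\gamma=4(r+p)\|h\|^2\|\xi\|^2,\qquad
\gamma'W\gamma=2s\bigl(\|h\|^2\|K'\xi\|^2+\|a-b\|^2\bigr).
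\]
In particular $W\succ0$. For fixed $\xi\ge0$, the ratio is largest at $a=b=\xi/2$. Hence
\[
\lambda^*=\frac{2(r+p)}{s}\ \max_{\xi\ge0,\ \xi\ne0}\frac{\|\xi\|^2}{\|K'\xi\|^2}.
\]
The factor in front is known. The maximum is at least $p^{-1/2}/8$ if $\varphi$ is satisfiable, and at most $2p^{-1+\varepsilon/2}$ otherwise. For large $p$ the quotient of these bounds exceeds $p^{1/2-\varepsilon}$.
\end{proof}

\section{Conclusion}\label{s6}

Unless $\mathrm P=\mathrm{NP}$, the best polynomial-time approximation factor for the discriminant ratio of $p$ distributional variables is $p^{1/2+o(1)}$. The same exponent governs the constrained fractional quadratic problem and the maximization of the squared norm over a section of the simplex. The zero gaps observed by \citet{dba20} thus reflect their data: no efficiently computable bound can guarantee them in general. At the same time, no efficiently computable bound has a better worst-case exponent than the doubly non-negative bound they chose.

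These are worst-case statements. In the hard tables the number of subintervals or of groups grows with $p$, and the degree of the polynomial reduction grows quickly as $\varepsilon\to0$. We leave open which statistical conditions make the relaxation exact, and whether the exponent in Corollary~\ref{corMain}(iv) can be raised for indefinite objectives.

\end{document}
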